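\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lmm}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\sth}{\mathrel{:}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\ab}{ab}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{Almost Polynomial Bounds for Approximate Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite $K$-approximate subgroup of an arbitrary group is covered by $\exp((\log K)^{1+o(1)})$ cosets of a finite-by-nilpotent subgroup. The exponent $1$ is optimal. The main step is a version of Jordan's theorem for rough groups of Euclidean isometries.
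\end{abstract}

\maketitle

\section*{Introduction}
Building on Hrushovski's Lie Model Theorem \cite{H12}, Breuillard, Green and Tao \cite{BGT12} showed that a finite $K$-approximate subgroup is covered by boundedly many cosets of a finite-by-nilpotent subgroup, as conjectured by Helfgott and Lindenstrauss. The first step towards a Lie model is to find large sets of almost periods. This can be done by the method of Sanders \cite{S10} (see also \cite{CS10}), which was made definable by Massicot and Wagner \cite{MW15} and extended to rough approximate subgroups by Rodr\'\i guez Fanlo and Wagner \cite{RW22}. The Lie model itself comes from a limit, and gives no value for the number of cosets.

Explicit bounds are very recent. An effective structure theorem, with logarithmic step and polylogarithmic rank, is given in \cite{Q26}. Jing and Tran \cite{JT26} announce the bound $\exp((\log K)^{O(1)})$, and report an independent proof by Gupta. On the other hand, a bound $K^{O(1)}$ is impossible \cite{BT16,E15}.

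There is a natural obstacle at $\exp((\log K)^2)$. The rigid motions of $\mathbb R^n$ that move the origin by at most $1$ have doubling $2^n$, but $\exp(cn^2)$ translates of a small identity neighbourhood are needed to cover them. To do better, one has to use finiteness to bound the number of rotational parts. This amounts to a nearly sharp form of Jordan's theorem for sets of isometries that are only locally and roughly closed under multiplication. We prove such a theorem, and obtain the optimal exponent. \medskip

\begin{theorem}\label{t:main} For every $\varepsilon>0$ there is $C$ with the following property. If $A$ is a finite $K$-approximate subgroup of any group, there are $H\trianglelefteq N\leq\langle A\rangle$ such that $N/H$ is nilpotent, $H\subseteq A^m$ for some $m\le C(\log 2K)^\varepsilon$, and $A$ is covered by
\[\exp\big(C(\log 2K)^{1+\varepsilon}\big)\]
left cosets of $N$.
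\end{theorem}

\begin{cor}\label{c:main} For every $\varepsilon>0$ there is $C$ such that, with $n(K)=\lfloor\exp(C(\log 2K)^{1+\varepsilon})\rfloor$:
\begin{enumerate}
\item A finite subset $A$ of a group with $|A^2|\le K|A|$ is covered by $n(K)$ left cosets of a finite-by-nilpotent subgroup.
\item If the closed balls $\mathbb D_r$ at the identity of a left invariant metric on a group satisfy $|\mathbb D_2|\le K|\mathbb D_1|<\infty$, then $\langle\mathbb D_{1/n(K)}\rangle$ has a finite-by-nilpotent subgroup of index at most $n(K)$.
\end{enumerate}
\end{cor}

We make no claim about nilprogressions. The proof depends on the classification of finite simple groups, only through a theorem of Sabatini \cite{Sa22}.

Section \ref{s:periods} finds almost periods at an almost polynomial cost. The idea of playing a product against a fibre at the minimum of an entropy functional comes from Gowers, Green, Manners and Tao \cite{GGMT25}, who work in abelian groups. Section \ref{s:models} builds a rough action on a Euclidean space of dimension $(\log K)^{1+o(1)}$. The dimension bound adapts Ozawa's entropy argument \cite{O18}, and the use of a centre and of fading weights is close to the weighted Peter--Weyl theorem of \cite{JT26}. Section \ref{s:gleason} adapts the Gleason lemmas of \cite[Section 8]{BGT12}.

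Sections \ref{s:discrete} to \ref{s:jordan} prove the rough Jordan theorem. If there are too many rotational parts, then generic tuples of vectors have non-trivial stabilisers, and orbits are dense in the directions that these move. A volume count, modelled on the elliptic terms of Selberg's trace formula, then bounds the centraliser of $g$ from below in terms of $|\det(1-g)|^{-1}$. By induction, this centraliser has a large commuting subset, in which a Riesz product finds an element of much smaller determinant. This cannot go on for long. \medskip

\textbf{Notations:} Symmetric sets contain $1$. A $K$-approximate subgroup is a symmetric set $A$ with $A^2\subseteq EA$ and $|E|\le K$. We put $[g,h]=ghg^{-1}h^{-1}$. We use local groups as in \cite[Appendix B]{BGT12}, and say that $S^n$ is defined if all words of length at most $n$ in $S$ have a value independent of the bracketing. Shannon entropy and mutual information are written $\HH$ and $\II$. For matrices, $\|\cdot\|$ is the operator norm and $|\cdot|$ the Hilbert--Schmidt norm. We write $X\lesssim Y$ for $X=O(Y)$. Gaussian vectors are standard unless a scale is given.

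\section{Almost Periods}\label{s:periods}
In this section $A$ is a finite $K$-approximate subgroup and $D=\log 2K$.

\begin{definition} A \emph{state} of length $\ell$ is a triple $(W,Y,x)$ of finitely valued random variables with $Y\in A$ and $x\in A^\ell$. Its \emph{cost} is $\log|A|-\HH(Y|W)$ and its \emph{radius} is $\sqrt{\II(Y;x|W)}+\sqrt{\II(Y;Yx|W)}$.
\end{definition}

\begin{lmm}\label{l:moves} Consider a state of length $\ell$, cost $c$ and radius $r>0$, and let $0<\epsilon\le10^{-2}$. Among the states of length $\ell+3$, either one has cost $c$ and radius at most $(1-\epsilon)r$, or there are two whose costs add up to at most $2c+D+r^2$ and whose radii are at most $\sigma r$ and $(1+\sqrt{2\epsilon})r/\sigma$, for some $\sigma\in[1.4,2]$.
\end{lmm}
\begin{proof} Everything below is conditioned on $W$. Put $p^2=\II(Y;x)$ and $q^2=\II(Y;Yx)$. Passing to $(Y^{-1},Yx)$, we may assume $p\le q$. Let $Y'$ be a conditionally independent copy of $Y$ given $x$. Put
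\[u=Y'x,\quad t=YY'^{-1},\quad \iota=\II(Y;Y')\le p^2,\quad e^2=\II(Y';u|t).\]
We have $\II(Y,Y';u)=q^2+\II(Y;x|Y')=p^2+q^2-\iota$. Since $tu=Yx$, symmetry gives
\[\II(t;u)=\II(t;tu)=p^2+q^2-\iota-e^2.\]
Let $z=\sqrt{2(p^2+q^2-e^2)}\le\sqrt2\,r$. We build three states.

First, write $t=at'$ with $a\in E$ a function of $t$ and $t'\in A$. The state $((W,a),t',u)$ has radius at most $\sqrt2\,z$, and $\HH(t'|a)\ge\HH(t)-D$.

Second, the state $((W,t),Y',x)$ has radius at most $\sqrt2\,p+e$, since $\II(Y';x|t)\le\II(Y,Y';x)\le2p^2$. As $\HH(Y'|t)=2\HH(Y)-\iota-\HH(t)$, the first two costs add up to at most $2c+D+r^2$.

Third, resample $(Y,Y')$ given $t$, independently of $u$, and put $x'=Y'^{-1}u$. Then
\[\II(t;u)=\II(Y,Y';u)\ge\II(Y';Y'x')+\II(Y;x')-\iota,\]
and likewise $\II(t;tu)\ge\II(Y;Yx')+\II(Y';x')-\iota$. Adding these, one of $(W,Y,x')$ and $(W,Y',x')$ has radius at most $z$. Its cost is $c$.

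We may thus assume $z\ge(1-\epsilon)r$, and we put $\sigma=\sqrt2\,z/r$. If $z\ge r$, then $e\le(q-p)/\sqrt2$. The product $\sqrt2\,z(\sqrt2\,p+e)$ increases with $e$ on this range and equals $r^2$ at the end point, so $\sqrt2\,p+e\le r/\sigma$. If $z<r$, then $e^2\le(q-p)^2/2+\epsilon r^2$, so $\sqrt2\,p+e\le(1+\sqrt{2\epsilon})r/\sqrt2$, while $\sigma\le\sqrt2$.
\end{proof}

\begin{proposition}\label{p:periods} Let $n\ge1$ and $L=\log n+\log\log4K+10$. There is a symmetric set $S$ with $S^n\subseteq A^{O(L^4)}$ and $|S|\ge(2K)^{-O(L^2)}|A|$.
\end{proposition}
\begin{proof} Let $\epsilon=(100L)^{-2}$. For a state of radius $r\le10\sqrt D$, put $\xi=\min\{L,\log(10\sqrt D/r)\}$ and
\[\Phi=c-100D\xi^2+\epsilon D\ell.\]
Independent uniform $Y,x\in A$ give $c=0$ and $r\le\sqrt D$. Hence, a state within $\epsilon D$ of the infimum of $\Phi$ has $\xi\ge2$, $c\lesssim DL^2$ and $\ell\lesssim L^4$.

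Suppose $\xi\le L-2$. The first case of Lemma \ref{l:moves} lowers $\Phi$ by more than $\epsilon D$. In the second case, the two new values of $\xi^2$ add up to at least
\[2\xi^2+2(\log1.4)^2-2L\sqrt{2\epsilon}\ge2\xi^2+1/10.\]
As $r^2\le2D$, one of the two states lowers $\Phi$ by at least $D$. Therefore $\xi>L-2$, and $r\le1/100n$.

Fix a value of $W$ at which the cost and $\II(Y;x)+\II(Y;Yx)$ are at most three times their means. By Pinsker's inequality, with probability at least $1/2$ the value $y$ of $Y$ is such that the translate by $y$ of the law of $x$ is within $4r$ of the law of $Yx$ in total variation. The set $Y_0$ of these values has size at least $|A|e^{-6c-2}$. Let $S=Y_0^{-1}Y_0$. An element of $S^n$ moves the law of $x$ by at most $8rn<1$, so it lies in $A^{2\ell}$.
\end{proof}

\section{Rough Euclidean Models}\label{s:models}
From now on, $d$ is a large parameter. The letter $\lambda$ stands for a quantity bounded by $(\log d)^{O(1)}$, and $P$ for one bounded by $e^\lambda$. Both may change from line to line. The constants in a conclusion, and the size of $d$, may depend on those in the hypotheses. Models and representations have dimension $d^{O(1)}$. We write $\delta=e^{-T}$, where $T$ lies between two fixed positive powers of $d$. A quantity is \emph{negligible} if it is at most a fixed positive power of $\delta$.

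We use two facts of linear algebra without comment. A finite subset of an $n$-dimensional space has a \emph{spanning subset} of at most $n$ elements, of which the others are combinations with coefficients of modulus at most $1$. When we \emph{cut} a spectrum at $\theta$, we first lower $\theta$ by at most a half, so that it is at distance $\theta/d^{O(1)}$ from the spectrum. A unitary that commutes with the operator up to $\kappa$ then commutes with the spectral projections up to $d^{O(1)}\kappa/\theta$, and we restrict it to their images by taking unitary parts.

\begin{definition} A \emph{$\delta$-model} is a finite symmetric subset $\Gamma$ of a local group, with $\Gamma^{10}$ defined, together with a complex Hilbert space $V=V'\oplus V''$ and isometries $\gamma x=\rho(\gamma)x+b(\gamma)$ for $\gamma\in\Gamma$, where $\rho(\gamma)$ is unitary and trivial on $V''$. Put $\Gamma(r)=\{\gamma\sth|b(\gamma^{\pm1})|\le r\}$. We require that $1$ acts trivially, and that for $\gamma,\gamma'\in\Gamma(1/3)$ we have $\gamma\gamma'\in\Gamma$ and
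\[\|\rho(\gamma\gamma')-\rho(\gamma)\rho(\gamma')\|+|b(\gamma\gamma')-\gamma b(\gamma')|\le\delta.\]
The \emph{rank} of the model is $\dim V'$. We always discard the elements outside $\Gamma(1)$.
\end{definition}
Note that a product of any length is defined and stays in $\Gamma$, as long as its partial products are found in $\Gamma(1/10)$.

\begin{proposition}\label{p:model} Let $S$ be a finite symmetric subset of a local group. Suppose that $S^n$ is defined for $n=\lfloor e^T\rfloor$, and that $|S^n|\le e^h|S|$ with $1\le h\le d^{O(1)}$. Then there is a $\delta'$-model $\Gamma\subseteq S^n$ with $\log(1/\delta')=T/\lambda$, $\dim V\le\lambda h/T$ and $|\Gamma(\delta')|\gtrsim|S|$.
\end{proposition}
\begin{proof} All elements and all supports of functions below lie in $S^{n/2}$, so translations are isometries of $\ell^2$ wherever we use them. Let $n_0=\lfloor n^{1/5}\rfloor$ and $B=S^{2n_0}$. For some $i\le n_0$, the normalised indicator $F$ of $S^i$ satisfies $|sF-F|^2\lesssim h/n_0$ for all $s\in S$.\smallskip

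\emph{A centre.} For $n_0^{-1/4}\le r\le n_0^{-1/8}$, let $J(r)$ be the maximum of
\[\log\Theta_r(f)-10(h+2)|f-F|-\ell/n_0^2,\qquad\Theta_r(f)=\sum_{\gamma\in B}e^{-|\gamma f-f|^2/r^2},\]
over $\ell\le n_0^4$ and real functions $f$ on $S^\ell$. Then $j(r)=J(r)-\log|S|+2$ is increasing with values in $[1,h+2]$. Let $P_0=e^\lambda$ be large. By the pigeonhole principle, there is $r$ with
\[j(P_0r)-j(r)\le a\coloneqq\lambda j(r)/T.\]
Take a maximiser $f$ for this $r$. It has $|f-F|\le1/10$ and $\ell\le(h+1)n_0^2$, and $|\gamma f-f|>1$ for $\gamma\notin B$. Put $\beta(\gamma)=(\gamma f-f)/r$, and let $\mu$ be the symmetric probability measure on $B$ proportional to $e^{-|\beta|^2}$. It satisfies $\mu(|\beta|>x)\le e^{h+1-x^2}$.

Let $\bar\beta=\EE_\mu\beta$. Replacing $f$ by $(f+\mu f)/2$ lowers $\EE_\mu|\beta|^2$ by at least $|\bar\beta|^2$, by the spectral theorem. By Jensen's inequality it raises $\log\Theta_r$ by as much. Thus $|\bar\beta|^2\le5(h+2)r|\bar\beta|+2/n_0$, and $|\bar\beta|\le Pr$ is negligible.\smallskip

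\emph{The dimension.} Let $Z_t$ be the random walk with steps $\mu$. Gibbs' inequality at the scale $P_0r$ gives
\[\log\Theta_r(f)\le\HH(Z_1)\le\HH(Z_t)\le\log\Theta_r(f)+2a\qquad(t\le2\sqrt{P_0}).\]
Let $Q=\EE_\mu\,\beta\otimes\beta$, of trace $d^{O(1)}$, and $Q_t=\frac1t\sum_{i<t}\EE\,Z_iQZ_i^{-1}$. Up to negligible errors, $\beta(Z_t)$ is a martingale of covariance $tQ_t$. Let $\theta$ and $1/P_1$ be large negative powers of $d$, chosen in this order. We claim that
\begin{equation}\label{e:trace}\alpha\coloneqq\tr\big((Q_t+\theta)^{-1}Q_s\big)\lesssim a\qquad(P_1s\le t\le\sqrt{P_0}).\end{equation}
Put $R=(Q_t+\theta)^{-1}$ and $\varphi=\langle R\beta(Z_s),\beta(Z_{s+t})\rangle$. The mean of $\varphi$ is $s\alpha$ under the joint law, and $0$ under the product of the marginals. Telescoping shows that $|Q_{s+t}-Q_t|$ and $\EE|Z_sQ_tZ_s^{-1}-Q_t|^2$ are at most $d^{O(1)}s/t$, and Burkholder's inequality gives $\EE|\beta(Z_s)|^4\le d^{O(1)}s^2$. Hence, under either law,
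\[\EE\varphi^2\lesssim st\,\big(\alpha+d^{O(1)}\theta^{-2}\sqrt{s/t}\big)\lesssim st(\alpha+a).\]
As $\HH(Z_t)$ is concave in $t$, we have $\II(Z_s;Z_{s+t})\le4as/t$. This bounds the squared Hellinger distance between the two laws. By Cauchy--Schwarz, $(s\alpha)^2\lesssim as^2(\alpha+a)$, proving \eqref{e:trace}.

Let $L(t)=\log\det(1+Q_t/\theta)$ and $\Phi(t)=\tr Q_t(Q_t+\theta)^{-1}$, so that $\Phi\le L\le\lambda\Phi$. Concavity of $\log\det$ gives $L(s)\le L(t)+\alpha-\Phi(t)$. So either $\Phi(t)\lesssim a$, or $L(t/P_1)\le(1-1/\lambda)L(t)$. Descending from $t=P_1^{\lambda}$, which determines how large $P_0$ must be, we find $t\ge P_1$ with $\Phi(t)\lesssim a$. Then $Q_t$ has $O(a)$ eigenvalues above $\theta$, and by \eqref{e:trace} with $s=1$ the trace of $Q$ on the complement of their eigenspaces is $O(a\theta)$.

Cut $Q$ at $\sqrt\theta$, and let $\Pi$ be the projection on the upper subspace $V$. Then $\dim V\lesssim a$ and $\tr Q(1-\Pi)\lesssim a\sqrt\theta$.\smallskip

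\emph{The action.} Let $|\beta(\gamma)|\le x_0=d^{-C}$, with $C$ large. Outside a set of mass much less than $r^2$, we have $\mu(\gamma^{-1}x)/\mu(x)=1+O(d^{O(1)}|\beta(\gamma)|)$, with a bound independent of $\theta$. Averaging the identity $\beta(\gamma x)=\beta(\gamma)+\gamma\beta(x)$ and its tensor square, we get
\[\dist(\beta(\gamma),V)\le|\beta(\gamma)|/10+Pr,\qquad\|\gamma Q\gamma^{-1}-Q\|\le P(|\beta(\gamma)|+r).\]
Let $\delta'=e^{-T/\lambda_1}$ with $\lambda_1$ a large power of $\log d$, and $\Gamma=\{\gamma\sth|\beta(\gamma)|\le\delta'^2\}$. With $b=2\Pi\beta/\delta'^2$, and with $\rho$ the restriction of the translations to $V$, this is a $\delta'$-model after complexification.

Half of $\mu$ is mapped by $\beta$ into $P^{\dim V}$ balls of radius $x_0/2$. So $\{|\beta|\le x_0\}$ has at least $\Theta_r(f)P^{-\dim V}/2$ elements. For $\delta'^4\le x\le x_0$, the image of $\{|\beta|\le x\}$ is within $x/9$ of $V$, so $O(1)^{\dim V}$ translates of $\{|\beta|\le x/2\}$ cover this set. Therefore
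\[\log|\Gamma(\delta')|\ge\log|S|+j(r)-3-O(aT/\lambda_1)\ge\log|S|-3.\qedhere\]
\end{proof}

\section{Elements Close to the Identity}\label{s:gleason}
In this section $\Gamma$ is a $\delta$-model. Put $\|\gamma\|=|b(\gamma)|+\|\rho(\gamma)-1\|$ and $B(s)=\{\gamma\sth\|\gamma^{\pm1}\|\le s\}$. By pigeonholing, $|B(1/10)|\le\exp(d^{O(1)})|B(1/P)|$. The \emph{escape norm} is
\[e(\gamma)=\inf\{1/(k+1)\sth\gamma^i\in B(1/100)\text{ for }0\le i\le k\}.\]
An isometry satisfies $\|g^2\|\ge(2-\|g\|)\|g\|$. Hence, if $\gamma^i\in B(1/10)$ for all $i\le k$, then $\|\gamma^i\|\lesssim i/k+\delta$ for these $i$. It follows that, for $\gamma\in B(1/100)$ and $x\in\Gamma(1/10)$,
\[\|\gamma\|\lesssim e(\gamma)+\delta,\qquad e(\gamma)\lesssim\|\gamma\|+\delta,\qquad e(x\gamma x^{-1})\lesssim e(\gamma).\]

\begin{lmm}\label{l:gleason} We have $e(g_k\cdots g_1)\le P\sum e(g_i)$ if $\sum e(g_i)\le1/P$, and $e([g,h])\le Pe(g)e(h)$ if $e(g),e(h)\le1/P$.
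\end{lmm}
\begin{proof} We follow \cite[Theorem 8.1]{BGT12}, keeping track of the constants. Let $s=10^{-3}$ and $\epsilon>0$. A path $x,g_1x,g_2g_1x,\ldots$ in $B(1/10)$ has length $\sum(e(g_i)+\epsilon)$. Let $d_0$ be the distance from $1$ to the complement of $B(s)$, truncated at a small constant, and put $\varphi(x)=(1-\dist(B(s),x)/d_0)_+$. For a probability measure $\nu$ on $B(s)$, the function $\Phi=\nu*\varphi$ equals $1$ at $1$ and vanishes outside $B(5s)$. Writing $\partial_g=g-1$, we have
\begin{equation}\label{e:second}\|\partial_g\partial_h\Phi\|_\infty\le\|\partial_h\nu\|_1\max_{y\in B(3s)}\|\partial_{y^{-1}gy}\varphi\|_\infty\lesssim\|\partial_h\nu\|_1(e(g)+\epsilon)/d_0.\end{equation}

Let $\kappa$ be a small constant. By pigeonholing the radius, there are $s_1=1/P$ and a ball whose uniform measure $\nu$ has $\|\partial_h\nu\|_1\le\kappa$ for $h\in B(s_1)$. Apply the identity $k\partial_g=\partial_{g^k}-\sum_{i<k}\partial_g\partial_{g^i}$, with $k$ a small multiple of $s_1/(e(g)+\epsilon)$. It gives
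\[\|\partial_g\Phi\|_\infty\lesssim(e(g)+\epsilon)(1/s_1+\kappa/d_0).\]
Unless $d_0\gtrsim s_1$ already, a path of length $d_0$ leaves $B(s)$, and a bounded number of repetitions of it leaves $B(5s)$. Summing along them, $1\lesssim d_0/s_1+\kappa$. So $d_0\ge1/P$ uniformly in $\epsilon$, and we may take $\epsilon=0$. Repeating the path $g_1,\ldots,g_k$ now gives the first claim.

Next, take $\nu(x)$ proportional to $(e^{-L\dist(1,x)/d_0}-e^{-L})_+$, with $L$ a large power of $d$. Since $B(1/P)$ is within distance $d_0/2$ of $1$, we have $\|\partial_h\nu\|_1\le Pe(h)$. By \eqref{e:second}, $\|\partial_{[g,h]}\Phi\|_\infty\le Pe(g)e(h)$. Finally, $\gamma^i\in B(5s)$ as long as $i\|\partial_\gamma\Phi\|_\infty<1$.
\end{proof}

\begin{lmm}\label{l:descent} For a small enough $\eta=1/P$, the matrices $\rho(g)$ with $g\in B(\eta)\cap\Gamma(\delta^{1/2})$ commute up to $\delta^{1/5}$.
\end{lmm}
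\begin{proof} This is a rough form of the classical argument of Bieberbach and Frobenius. Suppose that $g,h$ are a counter-example. Put $\xi(\gamma)=(\rho(\gamma)-1,b(\gamma))$, and let $L$ be the normal operator $(X,b)\mapsto(\rho(g)X\rho(g)^{-1}-X,\rho(g)b-b)$. Let $\xi_0=\xi([g,h])$ and $\kappa=|\xi_0|\gtrsim\delta^{1/5}$.

For $X=\rho(h)-1$, normality gives $|L^2X|\ge|LX|^2/|X|$. As $\rho([g,h])-1$ is $(LX)\rho(h)^{-1}$ up to $O(\delta)$, we get $|L\xi_0|\ge P_1\kappa^2$, where $P_1$ can be made as large as we wish by lowering $\eta$. So, for some singular value $t$ of $L$, the corresponding component of $\xi_0$ has norm $\alpha\kappa$ with $t\alpha\ge P_1\kappa/P$. Cut the singular values just below $t$, let $\Pi$ be the upper projection, and consider the cone
\[\mathcal C=\{\xi\sth|\Pi\xi|\ge\alpha|\xi-\Pi\xi|\}.\]
Call $u$ \emph{good} if, for some $k$, we have $u^i\in B(10^{-3})$ for $i\le k$, while $\xi(u^k)$ lies in $\mathcal C$ and has norm in $[\kappa,3\kappa]$. Then $[g,h]$ is good, and a good $u$ has $0<e(u)\lesssim\kappa/k$.

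Let $u$ be good and $u'=[g,u]$. By Lemma \ref{l:gleason}, $e(u')\le e(u)/2$. The elements $u'^k$ and $[g,u^k]$ differ by $O(k^2)$ conjugates of commutators of escape norm at most $Pe(u)^2$. Hence
\[\xi(u'^k)=L\xi(u^k)+O(P\kappa^2).\]
The error is much smaller than $t\alpha\kappa/P$. By the gap at the cut, $\xi(u'^k)$ satisfies the inequality defining $\mathcal C$ with a spare factor $1+1/P$, and its norm lies in $[\kappa^2,\kappa]$. Squaring $i$ times multiplies it by $2^i$ up to $O(P\kappa^2+2^iP\delta)$, as long as the norm stays below $3\kappa$. So $u'$ is good. As $\Gamma$ is finite, this is absurd.
\end{proof}

\begin{lmm}\label{l:diagonal} Finitely many unitary matrices that commute pairwise up to $\delta$ are diagonal up to $P\delta^{1/3}$ in some orthonormal basis.
\end{lmm}
\begin{proof} Let $X_i$ be a spanning subset of their real and imaginary parts, and $X=\sum g_iX_i$ with $g$ Gaussian. Let $\psi(X)=\sum_ll\,x_l$, where $x_1\le x_2\le\cdots$ are the eigenvalues. It is the maximum of $\sum_ll\langle Xe_l,e_l\rangle$ over orthonormal bases, so it is convex. With $s=\delta^{1/3}$, the second differences $\psi(X+sX_i)+\psi(X-sX_i)-2\psi(X)$ are non-negative. Transferring the difference to the Gaussian density shows that their means are at most $Ps^2$. Fix $X$ for which they are all at most $Ps^2$, and work in an eigenbasis of $X$.

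Rotating two basis vectors by $\pm\pi/4$, with a suitable phase, shows that $2s|(X_i)_{kl}|\le Ps^2+|x_k-x_l|$. Commutation gives $|x_k-x_l||(X_i)_{kl}|\le P\delta$. Thus $|(X_i)_{kl}|\le Ps$ for $k\ne l$.
\end{proof}

\section{Discrete Representations}\label{s:discrete}
\begin{definition} A map $\tau$ from a symmetric subset of a local group to $\mathrm U(w)$ is a \emph{discrete representation} if it is multiplicative up to $\delta$, and each $\|\tau(\gamma)-1\|$ is either at most $\delta$ or at least $1/P$. Elements with negligibly close images are in the same \emph{class}, and elements \emph{commute} if their commutator is in the trivial class. We write $\ent S$ for the logarithm of the number of classes meeting $S$, and $\ab S$ for the maximum of $\ent$ over the commuting subsets of $S$.
\end{definition}
We only use these notions well inside the domain, where the classes form a local group. Always $\ent S\le\lambda w^2$, and $\ab S\le\lambda w$ by Lemma \ref{l:diagonal}.

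\begin{lmm}\label{l:sharp} Let $\Gamma$ be a $\delta$-model of rank $m$. There is a $\delta^{1/20}$-model $\Gamma^\sharp\subseteq\Gamma(\delta^{1/2})$ of rank $2m$, with linear part $\rho\oplus\rho|_{V'}$, on which $\rho$ is discrete. Moreover, $e^{O(mT)}$ translates of $\Gamma^\sharp(\delta^{1/20})$ cover $\Gamma(\delta)$.
\end{lmm}
\begin{proof} Apply Lemmas \ref{l:descent} and \ref{l:diagonal} on $V'$, and let $v$ be the normalised sum of the basis vectors. For $\gamma\in B(\eta)\cap\Gamma(\delta^{1/2})$, we have $\|\rho(\gamma)-1\|\le P(|\rho(\gamma)v-v|+\delta^{1/15})$. Take $b^\sharp(\gamma)=\delta^{-1/2}(b(\gamma),\rho(\gamma)v-v)$, and pigeonhole $\rho(\gamma)v$.
\end{proof}

We need two quoted results. By \cite{Sa22}, a finite group of order $n\ge3$ has a nilpotent subgroup of class at most $2$ and order at least $n^{1/(32\log\log n)}$. By \cite{Tr12}, the average of $J$ independent copies of a random $n\times n$ contraction is within $1/10$ of its mean, except with probability $2ne^{-cJ}$. If the contraction is positive with mean at least $\theta$, the average is at least $\theta/2$, except with probability $ne^{-J\theta/8}$.

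Put $D_0(S)=S$ and $D_{i+1}(S)=\{[g,h]\sth g,h\in D_i(S)\}$. The first item below is a local version of the Alon--Roichman theorem \cite{AR94}.

\begin{lmm}\label{l:abelian} Let $S$ be finite and symmetric, and let $\tau$ be discrete on $S^P$, for a large enough $P$ depending on the gap and the dimension.
\begin{enumerate}
\item There is $S_0\subseteq S^P$ of size at most $\lambda$ such that any element commuting with $S_0$ commutes with $S$.
\item If $D_1(S)$ commutes with $S$, or if the classes of $S$ form a group, then $\ent S\le\lambda\ab S^P$.
\item If $r=O(\log d)$, then $\ent S\le\lambda\big(\ab S^P+\ent D_r(S^{4r+4})^P\big)$.
\end{enumerate}
\end{lmm}
\begin{proof} (1) Consider the lazy symmetric walk on a spanning subset of $\tau(S)$, acting on matrices by conjugation, with averaging operator $0\le A\le1$. Let $P_1$ be large. For each $i\le\lambda$, choose $\lambda$ random words of length $P_1^i$. We may assume that their average is within $1/10$ of $A^{P_1^i}$, and that each of them is within $\kappa=d^{O(1)}P_1^{-1/2}$ of the identity on the subspace where $1-A<P_1^{-i-1}$.

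Let $X=\tau(\gamma)$ commute with all these words, and let $X_i$ be its component where $1-A\ge P_1^{-i}$. Then
\[(1-1/e)|X_i|\le|(1-A^{P_1^i})X_{i+1}|\le|X_{i+1}|/10+2\kappa|X|.\]
Hence $|X_1|\lesssim\kappa|X|$, and $X$ commutes with $\tau(S)$ up to $d^{O(1)}\kappa$. We conclude by discreteness.

(2) In the first case, let $\mathcal T$ be a maximal commuting subset of $S^2$, and let $\mathcal T_0$ be given by (1). The elements $[\gamma,a]$, for $\gamma\in S$ and $a\in\mathcal T_0$, commute with each other. Prescribing their classes costs $\lambda\ab S^P$. If $\gamma$ and $\gamma'$ give the same classes, then $\gamma^{-1}\gamma'$ commutes with $\mathcal T$, so it belongs to $\mathcal T$. The second case follows from the first by \cite{Sa22}.

(3) We find $S\supseteq A_r\supseteq\cdots\supseteq A_0$ such that $Z_i=A_i^{-1}A_i$ commutes with $D_i(Z_i^{2i+1})$. To get $A_r$, apply (1) to $D_r(S^{4r+2})$ and pigeonhole the conjugates of the resulting $\lambda$ elements. This costs $\lambda\ent D_r(S^{4r+4})^P$. To get $A_i$, do the same with $D_i(Z_{i+1}^{2i+1})$, conjugating by a left translate of $A_{i+1}$ contained in $Z_{i+1}$. The conjugates lie in $D_i(Z_{i+1}^{2i+3})^P$, to which (2) applies. At the end, $Z_0$ is commuting.
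\end{proof}

\begin{cor}\label{c:small} If $\tau$ is a discrete representation of a model $\Gamma$, then $\ent B(\eta)\le\lambda\ab\Gamma$ for a small enough $\eta=1/P$.
\end{cor}
\begin{proof} Apply (3) to $S=B(\eta)$, with $2^r$ a large power of $d$. By Lemma \ref{l:gleason}, the elements of $D_r(S^{4r+4})$ have escape norm at most $2^{-2^r}$. So the powers of this set stay in $B(1/100)$ for more steps than there are classes. Their classes therefore stabilise to a finite group, and (2) applies.
\end{proof}

\begin{definition} Let $\mathrm J(a,t)$ be the following statement. Let $\Gamma$ be a $\delta$-model of rank $m\le d^a$, with $T\ge d^t$. Let $\tau$ be a discrete representation of $\Gamma$ whose trivial class acts on $V'$ with trivial linear and translation parts, up to $\delta$. Then
\[\ent_\tau\Gamma(\delta)\le\lambda(\ab_\tau\Gamma+m+1).\]
\end{definition}
By Corollary \ref{c:small}, $\mathrm J(a,t)$ holds for $a<0$. We shall prove it for all $a$ and all $t>0$. It is used through the next lemma.

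\begin{lmm}\label{l:reset} Let $\tau:S^n\to\mathrm U(w)$ be discrete, with $n=\lfloor\delta^{-c}\rfloor$ for a constant $c>0$, and let $\ent S^{n/10}\le\ent S+h$ with $h\ge1$. If $\mathrm J$ holds for rank $\lambda h/T$ and precision $T/\lambda$, then $\ent S\le\lambda(w+h/T+1)$.
\end{lmm}
\begin{proof} Apply Proposition \ref{p:model} in the local group of classes. There $\tau$ is faithful, so $\mathrm J$ applies to the resulting model, and $\ab\le\lambda w$.
\end{proof}

\section{Generic Stabilisers}\label{s:generic}
Fix constants $a\ge0$ and $c>0$, and put
\[\Lambda=\lfloor d^c\rfloor,\qquad k=\Lambda^{100},\qquad M=e^\Lambda.\]
This section and the next prove the following bound.

\begin{proposition}\label{p:core} Let $\Gamma$ be a $\delta$-model of rank $m\le2d^a$, with $T\ge k^{13}$, on which $\rho$ is discrete. Suppose that $b(n)$ is fixed by $\rho(\Gamma)$ up to $P\delta$ for every $n$ in the trivial class. Suppose also that $\mathrm J(a-c,t)$ holds for some $t$ with $d^t=o(T)$. Then $\ent\Gamma(\delta)\le3mT$.
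\end{proposition}

Assume from now on that $\ent\Gamma(\delta)>3mT$. Note that $M$ exceeds any $P$, and that a negligible quantity stays so when multiplied by $M^{O(k^3)}$. Put
\[N=\lceil a/c\rceil+4,\qquad\epsilon=\delta^{1/1000N},\qquad r_\nu=\epsilon^{2(N+1-\nu)}\delta^{1/20}\quad(1\le\nu\le N).\]
Given a subspace $W$, a set $H\subseteq\Gamma$ has \emph{$\kappa$-corank} at most $s$ if there is $U\le W$ of dimension at most $s$ such that
\[\dist(x,U)\le(P/\kappa)\max_{\gamma\in H}|\rho(\gamma)x-x|+\kappa|x|\qquad(x\in W).\]
For $y\in V'$ and a tuple $u$ of vectors of $V'$, put
\[H(y,u)=\{\gamma\sth|\gamma y-y|\le\delta^{1/3},\ |\rho(\gamma)u-u|\le M^{-50},\ \|(\rho(\gamma)-1)|_{W^\perp}\|\le M^{-50}\}.\]

\begin{lmm}\label{l:support} There are $z\in V'$ of negligible norm, $W\le V'$ of dimension $w\ge k$, and $s\ge1$ such that:
\begin{enumerate}
\item If $|\gamma z-z|\le\delta^{1/20}$, then $\rho(\gamma)$ preserves $W$ up to $\delta^{1/200}$. The translation parts of the trivial class are orthogonal to $W$ up to $\delta^{1/2}$.
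\item For each $\nu$, and for Gaussian $\zeta\in V'$ and $u\in V'^k$, the set $H(z+r_\nu\zeta,u)$ has $M^{-10}$-corank at most $s$ with probability at least $1/P$.
\item Some $H_0\subseteq H(z,0)$ fixes a subspace of $W$ of dimension at least $\Lambda^{17}s$ up to $PM^{-10}$, and is such that $H_0\cap H(z,u)$ has $M^{-1}$-corank at most $w/k$ with probability at least $1/2$.
\end{enumerate}
\end{lmm}
\begin{proof} \emph{A random element.} Let $I=k^3$. For $x,\xi\in V'$ and a tuple $v$ of $k^8$ vectors of $V'$, give $\gamma\in\Gamma(1/10)$ the energy
\[\delta^{-1/2}\big(|\gamma x-x|+|\rho(\gamma)\xi-\xi|\big)+M^{200I}|\rho(\gamma)v-v|.\]
Represent each non-trivial class by an element of least energy $\mathcal E$, and choose one of these, $h$, with probability proportional to $e^{-\mathcal E}$. If $|x|,|\xi|\le1$ and $|v|\le P$, pigeonholing in $\Gamma(\delta)$ gives a non-trivial class of energy at most $1$. There are $\exp(d^{O(1)})$ classes, so $h$ has energy at most $P$, except with negligible probability.

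Given a point $y$ of negligible norm, take $v$ Gaussian, $\xi$ Gaussian at scale $\delta^{0.02}$, and $x=y-\sigma\xi$ with $\sigma$ a real Gaussian. Then $h$ moves $y$ by at most $P\delta^{1/2}$. Let $\phi$ be an increasing Lipschitz function, equal to $0$ below $1/4$ and to $1$ above $1$. For $1\le i\le I$, put
\[f_i(h)=\phi\big(M^{200i}(\rho(h)-1)^*(\rho(h)-1)\big),\qquad F_i(y,v)=\EE[f_i(h)\,|\,y,v].\]
The construction is equivariant: for $\gamma\in\Gamma(1/100)$ acting on $V'$, the matrices $F_i(\gamma y,\rho(\gamma)v)$ and $\rho(\gamma)F_i(y,v)\rho(\gamma)^{-1}$ agree up to $P\delta^{1/2}$.\smallskip

\emph{Slow variation.} We use the proof of the velocity averaging lemma \cite{GLPS88}. If $F(y)=\EE\,G(y-\sigma\xi,\xi)$, the Fourier transforms satisfy
\[|\hat F(\omega)|^2\le\EE|\hat G(\omega,\xi)|^2\cdot\EE\,e^{-(\omega\cdot\xi)^2}\lesssim\frac{\EE|\hat G(\omega,\xi)|^2}{1+\delta^{0.02}|\omega|}.\]
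Let $z_0$ be Gaussian at scale $\delta^{0.01}$, with density $p$, and apply this to $G=\sqrt{p(x)}\,\EE[f_i(h)|x,\xi,v]$. It follows that $\EE|F_i(z_0+e,v)-F_i(z_0,v)|$ is negligible for $|e|\le P\delta^{0.03}$.

We may therefore fix $z_0$ with the following property. Let $F_i(v)$ be the mean of $F_i(z_0+\delta^{0.03}\zeta,v)$ over Gaussian $\zeta$. Call $y$ \emph{good} if $\EE_v|F_i(y,v)-F_i(v)|$ is negligible for all $i$. Then $y=z_0+\delta^{0.05}\zeta$ is good, except with negligible probability.

If $|\gamma z_0-z_0|\le\delta^{0.04}$, then $\gamma$ nearly preserves the law of $z_0+\delta^{0.03}\zeta$. So $F_i(v)$ is equivariant under $\rho(\gamma)$, and $\Delta_i=\EE F_i(v)$ commutes with it, up to $P\delta^{0.01}$. Cut $\Delta_i$ at $M^{-100i}$, and let $W_i$ be the upper subspace, of dimension $w_i$. The operators $\Delta_i$ increase and $\tr\Delta_1\ge1$, so $1\le w_1\le w_2\le\cdots$. The spaces $W_i$ increase up to errors $O(M^{-50})$, which the term $\kappa|x|$ absorbs. Each $W_i$ satisfies (1) for any $z$ within $P\delta^{0.05}$ of $z_0$; for the second assertion, note that $f_i(h)$ nearly kills the vectors fixed by $\rho(\Gamma)$.\smallskip

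\emph{Fixed vectors.} Define $H_i(y,u)$ like $H(y,u)$, imposing the last condition for every $W_{i'}$ with $i'>i$. For $\kappa\in\{M^{-1},M^{-10}\}$, take a spanning subset of the operators $(\rho(\gamma)-1)|_{W_i}$ with $\gamma\in H_i(y,u)$. Let $\Fix_i^\kappa(y,u)\le W_i$ be the spectral subspace on which the sum of their squared moduli is at most $\kappa^2$. Then $H_i(y,u)$ fixes this subspace up to $P\kappa$, and it witnesses the $\kappa$-corank on $W_i$. We claim that, for good $y$, $i<I$ and a Gaussian tuple $u$ of at most $k^2$ vectors,
\begin{equation}\label{e:fix}\big\|\EE_u\,(\text{projection on }\Fix_i^\kappa(y,u))\big\|\lesssim k^{-2}.\end{equation}

On $W_i$, put $A(h)=\Delta_i^{-1/2}f_i(h)\Delta_i^{-1/2}$. Its factors commute up to negligible errors, which we omit. View $u$ as an initial segment of $v$, and let $\Sigma(u)=\Delta_i^{-1/2}\EE[F_i(v)|u]\Delta_i^{-1/2}$. This has mean $1$, and agrees with $\EE[A(h)|y,u]$. Let $Q(u)=\psi(M\Sigma(u))$, where $\psi$ is decreasing and Lipschitz, equal to $1$ below $1$ and to $0$ above $2$.

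Cut $\EE Q$ at $k^{-2}$, with upper projection $\Pi$. By equivariance, $\Pi$ commutes with $\rho(h)$, hence with $A(h)$ and $\Sigma(u)$. Split $k^6$ disjoint tuples $u_j$ off $v$. Except with probability $me^{-k^4/16}$, the average of the $\Pi Q(u_j)\Pi$ is at least $\Pi/4k^2$. The energy is symmetric in the entries of $v$, so
\[\tr\Pi=\EE\tr\Pi A(h)\le4k^2\,\EE\tr Q(u)\Sigma(u)+o(1)\le8k^2m/M+o(1).\]
Thus $\Pi=0$, that is, $\|\EE Q\|\le k^{-2}$.

Except with probability $PM^{-100(i+1)}$, the operator $f_{i'}(h)$ has norm below $1/2$ on $W_{i'}^\perp$ for all $i'>i$. In that case $h^l\in H_i(y,u)$ for $l\le10M^{100i}$. Averaging $|\rho(h^l)x-x|^2$ over these $l$ shows that a unit vector $x\in\Fix_i^\kappa(y,u)$ has a component at most $P/M$ in the image of $f_i(h)$. The exceptional $h$ contribute at most $PM^{-100}$ to $\EE\|A(h)\|$. So, outside a set of $u$ of probability $1/P$, we have $\langle\Sigma(u)x,x\rangle\le P/M^2$ for all such $x$. Then $|x-Q(u)x|\le P/\sqrt M$, and \eqref{e:fix} follows.\smallskip

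\emph{The choices.} There is an interval of $\Lambda^{19}$ indices, starting at some $i_0$, on which $w_i$ grows by a factor at most $1+k^{-2}$. It contains $i_1>i_0$ and $i_1+1$ with
\[w_{i_1+1}-w_{i_1}\le(w_{i_1}-w_{i_0+1})/\Lambda^{18},\]
since otherwise the right-hand side would grow geometrically beyond $m$. Put $W=W_{i_1+1}$.

Let $s(y)$ be an integer median of $\dim\Fix_{i_1}^{M^{-10}}(y,u)$, for $u\in V'^k$. It is positive, as the projections of the entries of $u$ are nearly fixed. For $z=z_0+\delta^{0.05}\zeta$ and $y=z+r_\nu\zeta'$, the pair $(z,y)$ is, up to a negligible error, a pair of conditionally independent copies given a midpoint. Hence, for each value $s'$, the set of $z$ with $s(z)=s'$ and $\mathbb P(s(y)=s'|z)<\beta$ has probability at most $2\beta$, for $\beta=1/P$. So we may fix a good $z$ with $\mathbb P(s(y)=s(z)|z)\ge1/P$ for all $\nu$. Then (2) holds with $s=s(z)+w-w_{i_1}$, and $w\ge k$ by \eqref{e:fix}.

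For (3), let $u^0$ consist of $\Lambda^{18}$ independent $k$-tuples $u_j$, and put $H_0=H_{i_0}(z,u^0)$. By \eqref{e:fix} and the choice of the interval, the corank condition holds with probability $1-o(1)$. Let $\Pi_j$ project on an $s(z)$-dimensional subspace of $\Fix_{i_1}^{M^{-10}}(z,u_j)$ if there is one, and be zero otherwise. Put $X=\sum\Pi_j$. With probability at least $1/2$, both $\tr X$ and $\tr X^2$ have the order of $\Lambda^{18}s(z)$, the latter by \eqref{e:fix}. As $\operatorname{rank}X\le\tr X$, there are then $\gtrsim\Lambda^{18}s(z)$ eigenvalues above $1/2$, and $H_0$ fixes their eigenspaces up to $PM^{-10}$. It also nearly fixes the complement of $W_{i_0+1}$ in $W$, of dimension at least $\Lambda^{18}(w-w_{i_1})$. The larger of these two spaces will do.
\end{proof}

The next lemma is a rough analogue of the principal orbit theorem: every orbit comes near the fixed space of a generic stabiliser.

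\begin{lmm}\label{l:cover} Let $\kappa\in\{M^{-1},M^{-10}\}$. Let $\mathcal N$ be a symmetric set whose words of length at most $P\kappa^{-4}$ act on a Euclidean space $E$ by isometries, with negligible errors. Suppose that, for Gaussian $x\in E$, with probability at least $1/P$ there is a subspace $U(x)$ of dimension at most $n_0$ such that
\[\dist(e,U(x))\le(P/\kappa)\max\{|\rho(h)e-e|\sth h\in\mathcal N,\ |hx-x|\le\kappa^3\}+\kappa|e|\]
for all $e\in E$. Then, for any probability measure on a ball of radius $P$ at the origin, there are $P^{n_0}$ points of norm at most $P$ such that all but $1/P$ of the mass is within $1/P$ of their images under words of length at most $\kappa^{-4}$.
\end{lmm}
\begin{proof} Fix $y$ in the ball, and let $f(x)$ be the minimum of $|\gamma y-x|^2+\kappa^3\operatorname{length}(\gamma)$ over these words. For $|x|\le P$, a minimiser $\gamma$ has length at most $P\kappa^{-3}$. Put $e=\gamma y-x$, and let $\zeta$ be a coordinate vector of length $\kappa^{3/2}$. If $h\in\mathcal N$ moves $x$ by at most $\kappa^3$, testing with $h\gamma$ at one of $x\pm\zeta$ and with $\gamma$ at the other gives
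\[f(x+\zeta)+f(x-\zeta)-2f(x)\le P\kappa^3-2|\langle\rho(h)e-e,\zeta\rangle|.\]
The left-hand side is always at most $2\kappa^3$. Its Gaussian mean is at least $-P\kappa^3$, by transferring the difference to the density. So $\max_h|\rho(h)e-e|$ has mean at most $P\kappa^{3/2}$.

Now average over $y$, and fix an $x$ for which $U(x)$ exists and the mean over $y$ obeys the same bound. Then $\dist(\gamma y,x+U(x))$ has mean at most $P\sqrt\kappa$. Take a net in a ball of $x+U(x)$.
\end{proof}

\section{Large Centralisers}\label{s:centralisers}
We keep $z$, $W$, $w$ and $s$. Traces and eigenvalues of group elements refer to $\rho|_W$. Put
\[J_\nu(\gamma)=\|(\rho(\gamma)-1)|_{W^\perp}\|+|(\gamma z-z)_{W^\perp}|/r_\nu,\]
and call $\gamma$ \emph{$\nu$-small} if $|\gamma z-z|\le Pr_\nu$ and $J_\nu(\gamma)\le PM^{-10}$. A product of $P$ such elements is again $\nu$-small. Let $q=1-d^{-C}$ with $C$ large, and put
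\[\chi(g)=-\log|\det(1-qg)|^2=2\sum_{l\ge1}\frac{q^l}{l}\operatorname{Re}\tr g^l,\qquad\chi^*(g)=1+\max_{|\omega|=1}\chi(\omega g).\]
Then $1\le\chi^*(g)\le\lambda w$. The function $\omega\mapsto\chi^*(g)-\chi(\omega g)$ is positive with mean $\chi^*(g)$, so its Fourier coefficients give
\begin{equation}\label{e:fourier}|\tr g^l|\le2l\chi^*(g)\qquad(1\le l\le w).\end{equation}
Call $g$ \emph{regular} if $|\tr g^j|\le w/\Lambda^2$ for $1\le j\le\Lambda^2$. Let $m(g)$ be the number of eigenvalues within $w^{-3}$ of $1$. By the Erd\H os--Tur\'an inequality \cite{KN74}, a regular $g$ has $m(g)\le\lambda w/\Lambda^2\le d^{a-c}$.

\begin{lmm}\label{l:packing} If $g$ is $\nu$-small, there is a symmetric set $S$ of $\nu$-small elements commuting with $g$ such that $\ent S\ge\chi(g)+k\chi^*(g)-\lambda ks$.
\end{lmm}
\begin{proof} Let $E=W\times W^k$, of real dimension $n$. We act affinely on the first factor, in the coordinate $(y-z)_W/r_\nu$, and linearly on the others. By Lemma \ref{l:support}(1), the action only depends on classes and has negligible errors. Let $\omega$ attain the maximum in $\chi^*(g)$, and let it act as a scalar on $W^k$ alone. It commutes with the action. Let $\hat g$ be the linear part of $\omega g$, and
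\[\mathcal E=\{x\in E\sth|(1-q\hat g)x|\le t\},\]
with $t=P$ large. If $v_t$ is the volume of a ball of radius $t$, then $\vol\mathcal E=v_t\,e^{\chi(g)+k\chi(\omega g)}$. Since $|(1-\hat g)x|\le|(1-q\hat g)x|/\sqrt q$, the isometry $\omega g$ moves each point of the $3n$-neighbourhood $\mathcal E^+$ of $\mathcal E$ by at most $t(1+1/n)$.

Apply Lemma \ref{l:cover} to the uniform measure on $\mathcal E$, with $\kappa=M^{-10}$ and with the elements of the sets $H(z+r_\nu\zeta,u)$, $|\zeta|\le P$. We find $x\in E$ and $Y\subseteq\mathcal E$, of volume at least $e^{-\lambda ks}\vol\mathcal E$, such that every $y\in Y$ is within $1$ of $\gamma_yx$ for some $\nu$-small $\gamma_y$.

Let $\mathcal G$ be the set of $\gamma$ with $|\gamma z-z|\le\delta^{1/20}$, $\gamma x\in\mathcal E^+$ and $J_\nu(\gamma)\le P_1M^{-10}$, where $P_1$ is large. These elements are $\nu$-small. Let $\mathcal H$ be a set of representatives for the classes of $\gamma^{-1}g\gamma$, $\gamma\in\mathcal G$. They have $J_\nu\le PM^{-10}$, with $P$ independent of $P_1$. The points $hx$, $h\in\mathcal H$, lie in the ball of radius $t(1+2/n)$ at $\omega^{-1}x$. By Cauchy--Schwarz, some $h_0\in\mathcal H$ satisfies
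\[\sum_{h\in\mathcal H}\vol\big(B(hx,n)\cap B(h_0x,n)\big)\gtrsim|\mathcal H|\,v_n^2/v_t.\]
Applying $\gamma_yh_0^{-1}$, for each $y\in Y$ we get
\[\sum_{\gamma}\vol\big(B(\gamma x,n+1)\cap B(y,n+2)\big)\gtrsim|\mathcal H|\,v_n^2/v_t,\]
the sum being over the classes in $\mathcal G$. Indeed, each $\gamma_yh_0^{-1}h$ that contributes lies in $\mathcal G$. Integrate over $Y$. Each class contributes $O(v_n^2)$, so $\mathcal G$ has $\gtrsim|\mathcal H|\vol(Y)/v_t$ classes. Hence $\gtrsim\vol(Y)/v_t$ of them give the same conjugate of $g$, and their quotients $\gamma\gamma'^{-1}$ commute with $g$.
\end{proof}

\begin{lmm}\label{l:commuting} Let $g$ be regular and $\nu$-small with $\nu<N$, and let $S$ be as above. There is a commuting set $\mathcal T$ of $(\nu+1)$-small elements which commute with $g$, such that $\ent S\le\lambda(\ent\mathcal T+m(g)+1)$.
\end{lmm}
\begin{proof} Cut the singular values of $g-1$ on $W$ at $w^{-3}$, with lower subspace $F$, so that $\dim F\le m(g)$. Put $R=r_\nu/\epsilon$. Let $\Gamma'$ be the set of $\gamma$ commuting with $g$ that satisfy $|\gamma z-z|\le10R$ and $\|(\rho(\gamma)-1)|_{W^\perp}\|\le10\epsilon$. They preserve $F$ up to $P\delta^{1/200}$. In $W$, commutation gives
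\[(\rho(g)-1)(\gamma z-z)=(\rho(\gamma)-1)(gz-z)+o(r_\nu),\]
so the component of $\gamma z-z$ in $W\ominus F$ is at most $Pr_\nu$. It follows that
\[b'(\gamma)=\big((\gamma z-z)_F/R,\ (\gamma z-z)_{W^\perp}/R,\ (\rho(\gamma)|_{W^\perp}-1)/\epsilon\big),\]
with linear part $\rho|_F\oplus1\oplus1$, makes $\Gamma'$ a $\sqrt\epsilon$-model of rank $\dim F\le d^{a-c}$. By Lemma \ref{l:support}(1), $\mathrm J(a-c,t)$ applies to it with $\tau=\rho$. So $\ent\Gamma'(\sqrt\epsilon)\le\lambda(\ab\Gamma'+m(g)+1)$.

Unitaries satisfy $\|[X,Y]-1\|\le2\|X-1\|\|Y-1\|$. Hence $D_r(S^{4r+4})^P\subseteq\Gamma'(\sqrt\epsilon)$ for $r=\lceil\log_2T\rceil$. Now apply Lemma \ref{l:abelian}(3), noting that the elements of $S^P$ and of $\Gamma'$ are $(\nu+1)$-small.
\end{proof}

\begin{lmm}\label{l:amplify} Let $g$ be $\nu$-small, and write $\chi^*=\chi^*(g)$.
\begin{enumerate}
\item If $m(g)\ge\Lambda^{15}\chi^*$, some regular $g^l$ with $|l|\le w$ has $\chi(g^l)\ge m(g)/2$.
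\item If $\chi^*\le w/\Lambda^{14}$, some regular $g^l$ with $|l|\le w$ has $\chi(g^l)\ge-\Lambda^{14}\chi^*$.
\item If $\mathcal T\cup\{g\}$ is a commuting set of $\nu$-small elements and $\ent\mathcal T\ge\Lambda^{22}\chi^*$, some regular $\nu$-small $g'$ has $\chi(g')\ge\Lambda\chi^*$.
\end{enumerate}
\end{lmm}
\begin{proof} Call $x$ \emph{suspect} if $|\tr x^j|>w/3\Lambda^2$ for some $1\le j\le\Lambda^2$. Let $L=\lceil w/\Lambda^7\chi^*\rceil$, and let $l$ be the difference of two independent uniform elements of $\{1,\ldots,L\}$. By \eqref{e:fourier}, for $j\le\Lambda^2$, any $L$ consecutive powers of $g^j$ have pairwise inner products at most $2w/\Lambda^5$. By Cauchy--Schwarz, a unitary has inner product above $w/3\Lambda^2$ with only $O(\Lambda^4)$ of them. Thus, for any fixed $x$ commuting with $g$,
\begin{equation}\label{e:suspect}\mathbb P(g^lx\text{ is suspect})\lesssim\Lambda^{13}\chi^*/w.\end{equation}
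An event of this probability contributes at most $\lambda\Lambda^{13}\chi^*$ to a mean of $\chi$. The law of $l$ has non-negative Fourier transform, so the series defining $\chi$ gives $\EE\chi(g^l)\ge m(g)$. This proves (1) and (2).

For (3), we use dissociated sets and Riesz products, as in \cite{Ch02}. Diagonalise $\mathcal T\cup\{g\}$ by Lemma \ref{l:diagonal}, and write $x^n=\prod x_i^{n_i}$ for $n\in\mathbb Z^w$. For independent uniform classes $x,x'$ of $\mathcal T$, the function $\|n\|=(\EE|x^n-x'^n|^2)^{1/2}$ is subadditive. Let $\kappa=1/P$ be small. Take a maximal set $R_0$ of indices such that each non-zero $e\in\{0,\pm1\}^{R_0}$ has $\|e\|\ge\kappa$. Every other coordinate is within $\kappa$ of such a vector, or of $0$. So, on half of $\mathcal T$, the coordinates in $R_0$ determine all the others up to $O(w\kappa)$. Distinct classes of $\nu$-small elements are $1/P$ apart on $W$, whence $|R_0|\ge\ent\mathcal T/\lambda$.

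Let $Q$ be a random sample of $\Lambda^5$ indices. Take a Lipschitz function $0\le\varphi_Q\le1$ of the sampled coordinates, equal to $1$ if $\max_{1\le j\le\Lambda^2}|\EE_{i\in Q}x_i^j|\ge0.8\Lambda^{-2}$, and to $0$ if this maximum is at most $0.5\Lambda^{-2}$. For fixed $x$, by Hoeffding's inequality and except with probability $1/P$, it equals $1$ if $x$ is not regular and $0$ if $x$ is not suspect. It is within $1/P$ of a trigonometric polynomial of degree $P_1$ in each sampled coordinate.

Let $t=\lambda\Lambda^5$, with $\lambda$ large. Call a non-zero $e\in\{0,\pm1\}^{R_0}$ \emph{related} to $Q$ if $\|e-n\|\le\kappa/2t$ for some $n$ supported on $Q$ with $|n|_\infty\le P_1$. There are no $t$ related vectors with disjoint supports. Otherwise, two of the $2^t$ subset sums of the corresponding $n$ would coincide, contrary to the choice of $R_0$. Split $R_0$ into $2t$ nearly equal parts. Then one part $R$ supports no related vector for at least half of the samples $Q$.

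Let $x$ be a product of $P_2$ independent quotients of pairs from $\mathcal T$, with $P_2$ large, so that $\EE x^n=(1-\|n\|^2/2)^{P_2}$. Put $g'=g^lx$, and tilt its law by the density $\prod_{i\in R}(1+\operatorname{Re}g'_i)$. Expand this product. The tilted measure has mass $1+o(1)$, and its Fourier coefficients are non-negative, with $\EE g'_i\ge1/2$ for $i\in R$. Thus $\EE\chi(g')\ge|R|/2\ge\Lambda^{16}\chi^*$.

For half of the samples $Q$, tilting changes the mean of $\varphi_Q$ by at most $1/P$, as all cross terms are at most $\exp(-P_2\kappa^2/8t^2)$. Averaging over these samples and using \eqref{e:suspect}, the tilted probability that $g'$ is not regular is $O(\Lambda^{13}\chi^*/w)$. So some regular $g'$ has $\chi(g')\ge\Lambda\chi^*$.
\end{proof}

Call $g$ \emph{admissible} if it is regular, $\chi^*(g)\ge\Lambda s$ and $\chi(g)\ge-k\chi^*(g)/2$.

\begin{lmm}\label{l:start} There is an admissible $1$-small element.
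\end{lmm}
\begin{proof} Let $L=\Lambda^{15}$. We first find a word $g$ of length at most $PM^4$ in $H_0^{\pm1}$ with $|\tr g^j|\le w/L$ for $1\le j\le L$. Choose a word ball $B$, of radius at most $PM^4$, whose number of classes at most doubles when the radius increases by $2M^4$. Call the larger ball $B^+$.

Take a uniform class $g$ in $B$. With $\alpha=1-1/L$ and independent Gaussians $x_0,\zeta_i\in W$, put $x_{i+1}=\alpha gx_i+\sqrt{1-\alpha^2}\,\zeta_i$. Let $D_i$ be the relative entropy of $(x_0,\ldots,x_i)$ with respect to the Gaussian measure $\mathsf g$. Write $y=(x_0,\ldots,x_{i-1})$ and $y'=(x_1,\ldots,x_i)$. The density of this tuple is $K_B(y,y')=\EE_{g\in B}K(gy,y')$, where $K$ is the Mehler kernel of correlation $\alpha$.

Apply Lemma \ref{l:cover} to the law of $y'$ on $W^i$, with $\kappa=M^{-1}$, using Lemma \ref{l:support}(3). All but $1/P$ of its mass is divided into $e^{\lambda Lw/k}$ cells. Any two points $y',y''$ of a cell are, up to $1/P$, images of each other under a word of length $2M^4$. The kernel $K$ is invariant, and its logarithm is $P$-Lipschitz on the relevant ball. So $K_B(y,y')\lesssim K_{B^+}(y,y'')$. Integrating over $y''$ gives $K_B(y,y')\lesssim1/\mathsf g(\text{cell of }y')$. Taking the mean of the logarithm and using data processing,
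\[D_i\le\lambda Lw/k+O(1)+D_{i-1}.\]
Thus $D_L\le\lambda L^2w/k=o(w/L^2)$.

Under $\mathsf g$, the event that $|\langle x_j,x_0\rangle|>w/10L$ for some $1\le j\le L$ has probability $\exp(-\Omega(w/L^2))$. So it has probability $o(1)$ for our chain. Given $g$, the product $\langle x_j,x_0\rangle$ is within $\lambda\sqrt w$ of $\alpha^j\tr g^j$ with high probability. This yields the required $g$.

By the inequalities of Erd\H os--Tur\'an and Koksma \cite{KN74}, $\chi^*(g)\le\lambda w/L\le w/\Lambda^{14}$. By Lemma \ref{l:support}(3), all powers $g^l$ with $|l|\le P$ are $1$-small and have $m(g^l)\ge\Lambda^{17}s$. If $\chi^*(g)\le\Lambda^2s$, then Lemma \ref{l:amplify}(1) gives an admissible power. Otherwise, take the power $g'$ given by Lemma \ref{l:amplify}(2). It is admissible if $\chi^*(g')\ge\chi^*(g)/\Lambda$. If not, start again with $g'$. This happens only a bounded number of times.
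\end{proof}

\begin{proof}[Proof of Proposition \ref{p:core}] Let $g$ be admissible and $\nu$-small, with $\nu<N$. If $m(g)\ge\Lambda^{15}\chi^*(g)$, apply Lemma \ref{l:amplify}(1). Otherwise, Lemma \ref{l:packing} gives $\ent S\ge k\chi^*(g)/3$, so Lemma \ref{l:commuting} gives $\ent\mathcal T\ge k\chi^*(g)/\lambda$, and Lemma \ref{l:amplify}(3) applies. In both cases we get a regular $(\nu+1)$-small $g'$ with $\chi(g')\ge\Lambda\chi^*(g)$, which is again admissible. Starting from Lemma \ref{l:start}, we reach an element with $\chi^*\ge\Lambda^{N-1}>\lambda w$, a contradiction.
\end{proof}

\section{The Rough Jordan Theorem}\label{s:jordan}
The bound of Proposition \ref{p:core} has an unwanted factor $T$. We remove it by applying the proposition at a low precision, and spreading the result over a much longer range of scales.

\begin{theorem}\label{t:jordan} The statement $\mathrm J(a,t)$ holds for all $a$ and all $t>0$.
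\end{theorem}
\begin{proof} Let $t(a)$ be the infimum of the $t>0$ for which $\mathrm J(a,t)$ holds, so that $t(a)=0$ for $a<0$. For $0<\beta\le c$, we show that
\begin{equation}\label{e:recursion}t(a)\le\max\big\{t(a-\beta),\ \max\{t(a-c),1300c\}+\beta\big\}.\end{equation}
A finite induction then gives $t(a)\le1300c+\beta(\lfloor a/c\rfloor+1)$ for $a\ge0$. Letting $\beta$ and then $c$ tend to $0$ proves the theorem.

Let $t$ exceed the right-hand side of \eqref{e:recursion}, and let $\Gamma$ and $\tau$ be as in $\mathrm J(a,t)$. We may assume $m\ge1$. Write $\ab=\ab_\tau\Gamma$.\smallskip

\emph{Centralising the small elements.} Choose $\eta=1/P$ much smaller than $m^{-2}$ and than the radii in Lemma \ref{l:descent} and Corollary \ref{c:small}. Let $\Gamma_1$ be the set of elements of $\Gamma(1/10)$ that commute with $B(\eta)$ under $\tau$. It is a model, after rescaling $b$ and $\delta$ by a constant. Apply Lemma \ref{l:abelian}(1) to $B(\eta)$, and pigeonhole the conjugates of the resulting elements by $\Gamma(\delta)$. They lie in the ball of Corollary \ref{c:small}. So $S=\Gamma_1\cap\Gamma(10\delta)$ satisfies $\ent_\tau\Gamma(\delta)\le\ent_\tau S+\lambda\ab$. By the hypothesis on $\tau$, the elements of $B(\eta)$ commute with $\Gamma_1$ as isometries of $V'$, up to $O(\delta)$.\smallskip

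\emph{Passing to commutators.} Put $S_1=D_1(S^8)^P$. By Lemma \ref{l:abelian}(3), $\ent_\tau S\le\lambda(\ab+\ent_\tau S_1)$. We claim that $\rho$ is discrete on $S_1^n$, with precision $\delta^{1/3}$, for $n=\lfloor\delta^{-1/10}\rfloor$.

Let $g\in S_1^n$ have $\|\rho(g)-1\|\le\eta/2$, so that $g\in B(\eta)$. Split the spectrum of $\rho(g)|_{V'}$ at all gaps longer than $\delta^{1/2}$. The corresponding subspaces are preserved by $S$ up to $P\delta^{1/2}$. As $g$ is a product of commutators, its determinant on each of them is within $Pn\delta^{1/2}$ of $1$. The eigenvalues on one subspace are within $m\delta^{1/2}$ of each other and within $\eta$ of $1$. So they are within $\delta^{1/3}$ of $1$, as claimed. By Corollary \ref{c:small}, $\ent_\tau S_1\le\ent_\rho S_1+\lambda\ab$.\smallskip

\emph{The two precisions.} Choose $t_1$ with $\max\{t(a-c),1300c\}<t_1<t-\beta$, and put $T_1=d^{t_1}$ and $\delta_1=e^{-T_1}$. View $\Gamma_1$ as a $\delta_1$-model and apply Lemma \ref{l:sharp}. An element $g$ of the trivial $\rho$-class of $\Gamma_1^\sharp$ lies in $B(\eta)$. Hence, for $\gamma\in\Gamma_1^\sharp$,
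\[(\rho(\gamma)-1)b^\sharp(g)=(\rho(g)-1)b^\sharp(\gamma)+O(\delta_1^{1/2})=O(\delta_1^{1/20}).\]
So Proposition \ref{p:core} applies to $\Gamma_1^\sharp$. As $S_1^n\subseteq\Gamma_1(\delta_1)$, we get $\ent_\rho S_1^{n/10}\lesssim mT_1$. Now $\lambda mT_1/T\le\min\{m,d^{a-\beta}\}$ and $t>t(a-\beta)$, so Lemma \ref{l:reset} gives $\ent_\rho S_1\le\lambda m$. Altogether, $\ent_\tau\Gamma(\delta)\le\lambda(\ab+m)$.
\end{proof}

\section{Applications to Approximate Subgroups and Metric Groups}
\begin{proof}[Proof of Theorem \ref{t:main}] Put $d=\log2K$. Increasing $K$, we may assume that $d$ is large in terms of $\varepsilon$. Let $T_0=d^{\varepsilon/6}$ and $n=\lfloor e^{T_0}\rfloor$. Proposition \ref{p:periods} gives $S$ with
\[S^n\subseteq A^{O(T_0^4)},\qquad|S|\ge e^{-O(dT_0^2)}|A|,\qquad|S^n|\le e^{O(dT_0^4)}|S|.\]
By Proposition \ref{p:model}, there is a $\delta$-model $\Gamma\subseteq S^n$ with $T=T_0/\lambda$, of dimension at most $m=\lambda dT_0^3$, such that $|\Gamma(\delta)|\gtrsim|S|$.

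Take $\Gamma^\sharp$ from Lemma \ref{l:sharp}, and let $S'=\Gamma^\sharp(10\delta^{1/20})$, so that $|S'|\ge e^{-O(mT)}|S|$. Pigeonholing the translation parts, $e^{O(mT)}$ translates of $S'$ cover $\Gamma^\sharp(1/10)$. So Lemma \ref{l:reset} and Theorem \ref{t:jordan} give $\ent_\rho S'\le\lambda m$. The trivial class lies in $B(\eta)$, for any $\eta=1/P$. Therefore
\[|B(\eta)|\ge e^{-\lambda m}|S'|\ge e^{-\lambda dT_0^4}|A|.\]

Take $\eta$ small, $N=\langle B(\eta)\rangle$ and $H=\{\gamma\sth e(\gamma)=0\}$. By Lemma \ref{l:gleason}, $H\subseteq B(\eta)$ is a subgroup, and it is normalised by $B(\eta)$. Taking a commutator with an element of $B(\eta)$ halves the escape norm. As $\Gamma$ is finite, all long enough iterated commutators of the generators lie in $H$, so $N/H$ is nilpotent. Also, $H\subseteq\Gamma\subseteq A^{O(T_0^4)}$.

Finally, elements of $A$ in distinct left cosets of $N$ give disjoint translates of $B(\eta)$ inside $A^{O(T_0^4)}$. So $A$ meets at most $e^{\lambda dT_0^4}\le\exp(d^{1+\varepsilon})$ cosets.
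\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}] By \cite[Theorem 4.6]{T08}, a finite set with $|A^2|\le K|A|$ is covered by $(2K)^{O(1)}$ left translates of a finite $(2K)^{O(1)}$-approximate subgroup. So (1) follows from Theorem \ref{t:main}.

For (2), apply (1) to $\mathbb D_1$. It meets at most $n=n(K)$ left cosets of a finite-by-nilpotent subgroup $N$. As $\mathbb D_{1/n}^n\subseteq\mathbb D_1$, there is $i<n$ with $\mathbb D_{1/n}^{i+1}N=\mathbb D_{1/n}^iN$. Hence $N\cap\langle\mathbb D_{1/n}\rangle$ has index at most $n$ in $\langle\mathbb D_{1/n}\rangle$.
\end{proof}

\end{document}
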